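\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{On Brauer classes modulo cyclic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a central simple algebra of exponent $n$ over a field $F$. If $8\mid n$ and $\operatorname{char}F=0$, assume that $\sqrt{-1}\in F$. No other roots of unity are required. We prove the following.
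$(1)$ \textit{Cyclic algebras}: $A$ is Brauer equivalent to a tensor product of cyclic algebras and one further algebra, whose degree is bounded in terms of $n$ alone.
$(2)$ \textit{Crossed products}: $A$ is Brauer equivalent to a $G$-crossed product where the index of the center of $G$ is bounded in terms of $n$ alone.
$(3)$ \textit{Generic}: For $n$ a prime power invertible in $F$, the additional factor can be taken to be a specialization of a single Azumaya algebra over the coordinate ring of a torus.

As an application, a field with no cyclic extension of odd prime degree $p$ has Brauer $p$-dimension at most $(p-3)^{2}/2$.
\end{abstract}

\maketitle

\section{Introduction}

Crossed products and cyclic algebras are the two classical ways of writing down a Brauer class. In their work on generic graded Azumaya algebras, Aljadeff and Karasik \cite{AK} recall two of the basic problems concerning them.
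\begin{enumerate}
\item[(a)] Is each central simple algebra Brauer equivalent to a tensor product of cyclic algebras?
\item[(b)] Is it at least equivalent to a crossed product with abelian group?
\end{enumerate}
We refer the reader to \cite[Section 3]{ABGV} for the history of (a).

For an algebra of exponent $n$ over $F$, both answers are positive if $F$ contains a primitive $n$th root of unity, by the Merkurjev--Suslin theorem \cite{MS}. They are also positive if $n$ is a power of the characteristic, by Teichm\"uller's theorem \cite[Section 9.1]{GS}. For $n=p$ prime, Merkurjev \cite{Mer} proved that the $p$-torsion of $\Br(F)$ is generated by algebras of degree $p$, and by cyclic ones if $[F(\mu_p):F]\leq 3$. Matzri \cite{Mat5} obtained generation by cyclic algebras for $p=5$. This case follows also from the recent theorem of Belmans and Van den Bergh \cite{BV} that division algebras of degree $5$ are cyclic.

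For general $p$, Merkurjev's theorem puts no bound on the number of factors which may fail to be cyclic. Likewise, the crossed products obtained by applying the Merkurjev--Suslin theorem over $F(\mu_n)$ have metabelian groups whose commutator subgroups can be arbitrarily large. The purpose of this paper is to show that in both problems the defect is bounded, independently of the field and of the index of the algebra. We need a mild condition at the prime $2$.

\begin{defn}
Let $2^{a}$ be the largest power of $2$ dividing $n$. The pair $(F,n)$ is \textit{admissible} if $\operatorname{char}F=2$ or the extension $F(\mu_{2^a})/F$ is cyclic.
\end{defn}

This holds whenever $8\nmid n$, or $\operatorname{char}F>0$, or $\sqrt{-1}\in F$. We write $\sim$ for Brauer equivalence and $\varphi$ for Euler's function. Our main result reads as follows.

\begin{thm}\label{main}
Let $(F,n)$ be admissible and let $A$ be a central simple $F$-algebra of exponent dividing $n$.
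\begin{enumerate}
\item There are cyclic algebras $C_1,\ldots,C_r$ of degrees dividing $n$, and a central simple algebra $A_0$ of degree dividing $n^{\varphi(n)^2}$, such that
$$A\sim C_1\otimes_F\cdots\otimes_F C_r\otimes_F A_0 .$$
\item The algebra $A$ is Brauer equivalent to a $G$-crossed product with
$$[G:Z(G)]\leq \varphi(n)\,n^{\varphi(n)^2}.$$
\item If $n=p$ is an odd prime, $A_0$ may be taken to be a tensor product of at most $(p-3)^2/2$ algebras of degree $p$.
\end{enumerate}
If $(F,n)$ is not admissible, then $(1)$ and $(2)$ hold for $A\otimes_F A$.
\end{thm}

In particular, in the admissible case, the index of $A$ over the maximal abelian extension of $F$ divides $n^{\varphi(n)^2}$.

\begin{rem}
The theorem falls short of answering (a) and (b). We do not claim that $A_0$ can be omitted, and we do not decide whether algebras of prime degree are cyclic.
\end{rem}

A positive answer to (b) would imply that a field with no cyclic extension of degree $p$ has no $p$-torsion in its Brauer group. We can show that the Brauer $p$-dimension of such a field is finite.

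\begin{cor}\label{dimension}
Let $p$ be an odd prime and let $F$ be a field with no cyclic extension of degree $p$. Then for every central simple $F$-algebra $A$ of $p$-power exponent,
$$\ind(A)\ \text{ divides }\ \exp(A)^{(p-3)^2/2}.$$
\end{cor}

The proofs rest on a statement about Milnor's group $K_2$. For a field extension $E/F$, let $\{E^*,F^*\}$ be the subgroup of $K_2(E)$ generated by the symbols $\{x,f\}$ with $x\in E^*$ and $f\in F^*$. For a positive integer $m$ put
$$\ell(m)=\max\{0,\lfloor m/2\rfloor-1\}.$$

\begin{thm}\label{K2}
Let $E/F$ be any field extension of finite degree $m$. Every element of $K_2(E)$ is congruent modulo $\{E^*,F^*\}$ to a sum of at most $\ell(m)$ symbols.
\end{thm}

For $m\leq3$ this says that $K_2(E)=\{E^*,F^*\}$. That equality goes back to the method of Bass and Tate \cite{BT} and is the source of Merkurjev's condition $[F(\mu_p):F]\leq 3$. For arbitrary $m$ the closest earlier result is Becher's \cite{Bec}. It bounds the number of \textit{entries} outside $F$ which are needed in the generating symbols of $K_*(E)$, whereas Theorem \ref{K2} bounds the number of \textit{symbols}.

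Our argument is modelled on the familiar bound for the length of a sum of quaternion algebras in terms of the $u$-invariant (see \cite{Kahn}), and on Matzri's use of Kummer spaces to shorten sums of symbols over $C_d$ fields \cite{MatC}. There one needs a zero of a form of degree at least $2$. The point here is that modulo $\{E^*,F^*\}$ an $F$-\textit{linear} relation suffices, and such a relation exists over every field once there are more than $m$ terms.

The factor $A_0$ comes from one generic algebra, in the following sense.

\begin{thm}\label{generic}
Let $k$ be a field and let $n$ be a power of a prime different from $\operatorname{char}k$. Suppose that $k(\mu_n)/k$ is cyclic, of degree $m$. There exist a quasi-trivial $k$-torus $T$ and an Azumaya algebra $\mathcal U$ over $k[T]$, of degree dividing $n^{m^2}$, with the following property. For every field $F\supseteq k$ and every central simple $F$-algebra $A$ of exponent dividing $n$, there is $t\in T(F)$ such that
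$$A\sim C_1\otimes_F\cdots\otimes_F C_r\otimes_F\mathcal U_t,$$
where $\mathcal U_t$ is the specialization of $\mathcal U$ at $t$ and the $C_i$ are cyclic of degrees dividing $n$.
\end{thm}

Section $2$ contains the proof of Theorem \ref{K2}, which is elementary. In Section $3$ we write a Brauer class as a sum of corestrictions of symbols from cyclotomic extensions. In Section $4$ we construct $\mathcal U$ and prove Theorem \ref{generic}. Theorem \ref{main} and Corollary \ref{dimension} are deduced in Section $5$.

\section{Symbols over a finite extension}

Fix an extension $E/F$ of degree $m$. Let $Q=K_2(E)/\{E^*,F^*\}$, written additively, and let $[x,y]\in Q$ be the image of $\{x,y\}$. The bracket is bimultiplicative and depends on $x$ and $y$ only modulo $F^*$. It is alternating, because $\{x,x\}=\{x,-1\}$.

\begin{lem}\label{line}
Let $x,y\in E^*$ and let $s$ be a nonzero element of $Fx+Fy$. Then
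$$[s,\,sy/x]=[x,y].$$
\end{lem}

\begin{proof}
The left hand side equals $[s,y/x]$. If $s\in Fx$, this is $[x,y/x]=[x,y]$. If $s\in Fy$, it is $[y,y/x]=[x,y]$.

Otherwise, multiplying $x$ and $y$ by elements of $F^*$, we may assume $s=x+y$. The Steinberg relation then gives
$$0=[x/s,\,y/s]=[x,y]-[x,s]-[s,y]=[x,y]-[s,y/x].\qedhere$$
\end{proof}

The next definition imitates diagonal quadratic forms of trivial discriminant and their Clifford invariant.

\begin{defn}
A sequence $\mathbf x=(x_1,\ldots,x_r)$ in $E^*$ is \textit{balanced} if $r$ is even and $\prod_i x_i^{(-1)^i}\in F^*$. For such a sequence we put
$$c(\mathbf x)=\sum_{i<j}(-1)^{i+j+1}[x_i,x_j]\in Q .$$
The empty sequence is balanced, with $c=0$.
\end{defn}

\begin{lem}\label{sequences}
The following hold.
\begin{enumerate}
\item Every element of $Q$ has the form $c(\mathbf x)$ with $\mathbf x$ balanced.
\item If $\mathbf x$ is balanced of length $2h+2$, then $c(\mathbf x)$ is a sum of $h$ brackets.
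\end{enumerate}
\end{lem}

\begin{proof}
$(1)$ The sequence $(1,a,ab,b)$ is balanced, and
$$c(1,a,ab,b)=[a,ab]-[a,b]+[ab,b]=[a,b].$$
The concatenation of two balanced sequences is balanced, and $c$ is additive under concatenation. Indeed, up to sign the mixed terms add up to the bracket of the two alternating products, and these lie in $F^*$. Since every element of $Q$ is a sum of brackets, $(1)$ follows.

$(2)$ Let $r=2h+2$, $u_i=x_i^{(-1)^i}$ and $q_j=u_1\cdots u_j$. Thus $q_0=1$ and $q_r\in F^*$. We have
$$c(\mathbf x)=-\sum_{i<j}[u_i,u_j]=-\sum_{j=1}^{r}[q_{j-1},u_j]=-\sum_{j=1}^{r}[q_{j-1},q_j].$$
The terms with $j=1$ and $j=r$ vanish. Collecting the others in consecutive pairs, we obtain
$$c(\mathbf x)=\sum_{i=1}^{h}\,[q_{2i},\ q_{2i-1}/q_{2i+1}].\qedhere$$
\end{proof}

We shall use two moves on a balanced sequence.

\medskip
\textit{Type I}: Choose a nonzero $s\in Fx_i+Fx_{i+1}$ and replace the adjacent entries $(x_i,x_{i+1})$ by $(s,\ sx_{i+1}/x_i)$.

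\textit{Type II}: If $x_{i+1}/x_i\in F^*$, delete the entries $x_i$ and $x_{i+1}$.

\begin{lem}\label{moves}
Both moves produce a balanced sequence and leave $c$ unchanged.
\end{lem}

\begin{proof}
The alternating product depends on the pair $(x_i,x_{i+1})$ only through the ratio $x_{i+1}/x_i$. The terms of $c(\mathbf x)$ which involve the positions $i$ or $i+1$ add up to
$$[x_i,x_{i+1}]+\sum_{j\neq i,i+1}\pm\,[x_j,\ x_{i+1}/x_i],$$
where the signs depend only on $i$ and $j$.

A move of type I preserves the ratio, and it preserves $[x_i,x_{i+1}]$ by Lemma \ref{line}. For a move of type II, the ratio lies in $F^*$ and the displayed sum is zero. After the deletion the remaining entries keep their order and the parity of their positions, so the other terms of $c(\mathbf x)$ do not change.
\end{proof}

\begin{prop}\label{shorten}
Let $\mathbf x$ be a balanced sequence of length $r$ whose entries are linearly dependent over $F$. Then $c(\mathbf x)=c(\mathbf x')$ for a balanced sequence $\mathbf x'$ of length $r-2$.
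\end{prop}

\begin{proof}
Take a relation $f_1x_1+\cdots+f_jx_j=0$ with coefficients in $F$ and $f_j\neq0$. For $1\leq l\leq j$ put
$$s_l=f_lx_l+\cdots+f_jx_j .$$
Then $s_j\neq0$ and $s_1=0$. Let $i<j$ be the largest index with $s_i=0$.

We claim that for each $l$ with $i<l\leq j$, moves of type I lead to a sequence which begins with $x_1,\ldots,x_{l-1}$ and whose $l$th entry lies in $F^*s_l$. For $l=j$ no move is needed. Suppose $i<l<j$ and the claim holds for $l+1$. The element $s_l=f_lx_l+s_{l+1}$ is nonzero and lies in the $F$-span of the entries in positions $l$ and $l+1$. A move of type I at these positions, with $s=s_l$, proves the claim for $l$.

Now take $l=i+1$. The entry in position $i$ is $x_i$, and the entry in position $i+1$ is a nonzero $F$-multiple of $s_{i+1}=-f_ix_i$. Hence a move of type II applies, and Lemma \ref{moves} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{K2}]
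By Lemma \ref{sequences}$(1)$, a given element of $Q$ equals $c(\mathbf x)$ for some balanced $\mathbf x$. Choose $\mathbf x$ of minimal length $r$. Its entries are linearly independent over $F$ by Proposition \ref{shorten}, so $r\leq m$. If $r=0$ the element is zero. Otherwise, by Lemma \ref{sequences}$(2)$, it is a sum of $r/2-1\leq\ell(m)$ brackets.
\end{proof}

\begin{example}
No bound independent of $m$ is possible in Theorem \ref{K2}. Let $F=\mathbb C((t_1))\cdots((t_{2h}))$ and $E=F(\sqrt{t_1},\ldots,\sqrt{t_{2h}})$. The standard valuation of $E$, taken modulo the value group of $F$, is a homomorphism $v:E^*\to\mathbb F_2^{2h}$. For $x\neq0,1$, the vectors $v(x)$ and $v(1-x)$ are equal or one of them is zero. Hence $[x,y]\mapsto v(x)\wedge v(y)$ is well defined on $Q$. It maps $\sum_i[\sqrt{t_{2i-1}},\sqrt{t_{2i}}]$ to a bivector of rank $2h$, so this element is not a sum of fewer than $h$ brackets.
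\end{example}

\section{Corestrictions from cyclotomic extensions}

In this section and the next, $k$ is a field and $n=p^a>1$ is a power of a prime $p\neq\operatorname{char}k$. We assume that $L=k(\mu_n)$ is cyclic over $k$, with group $\Delta$ of order $m$. This is automatic if $p$ is odd.

For a field $F\supseteq k$ we identify the $n$-torsion of $\Br(F)$ with $H^2(F,\mu_n)$, and we write $(f)\in H^1(F,\mu_n)$ for the Kummer class of $f\in F^*$. The classes $\chi\cup(f)$, with $\chi\in H^1(F,\mathbb Z/n)$, are precisely those of the cyclic algebras of degree dividing $n$ (see \cite[Section 4.7]{GS}). Their sums form a subgroup, which we denote by $\Cyc_n(F)$.

We use two known theorems.

\begin{thm}[Merkurjev--Suslin \cite{MS}]\label{MSthm}
Let $E$ be a field and let $N$ be an integer invertible in $E$. The homomorphism $K_2(E)\to H^2(E,\mu_N^{\otimes2})$ given by $\{x,y\}\mapsto(x)\cup(y)$ is surjective.
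\end{thm}

\begin{thm}[Endo--Miyata \cite{EM}; see also \cite{CTS}]\label{EMthm}
Let $\Delta$ be a finite cyclic group and let $C$ be a $\Delta$-lattice with $H^1(H,C)=0$ for every subgroup $H\leq\Delta$. Then $C$ is a direct summand of a permutation lattice.
\end{thm}

Let $B=\Hom(\mu_n,\mathbb Z/n)$. This $\Delta$-module is a cyclic group of order $n$, and evaluation gives isomorphisms
$$B\otimes\mu_n\cong\mathbb Z/n,\qquad B\otimes\mu_n^{\otimes2}\cong\mu_n .$$
For $H\leq\Delta$, the order of $B^H$ is the number of $n$th roots of unity in $L^H$.

Let $\mathcal E$ be the set of distinct fields among $k(\mu_p),k(\mu_{p^2}),\ldots,k(\mu_n)$. For $E\in\mathcal E$ put $m_E=[E:k]$ and $H_E=\Gal(L/E)$. Let $n_E$ be the number of $n$th roots of unity in $E$, and fix a generator $b_E$ of $B^{H_E}$.

For a field $F\supseteq k$, the algebra $E_F=E\otimes_kF$ is a product of fields. We let $K_2(E_F)$ be the direct sum of their $K_2$-groups, and define
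$$\theta_E:K_2(E_F)\to H^2(F,\mu_n),\qquad \{x,y\}\mapsto\Cor_{E_F/F}\bigl(b_E\cup(x)\cup(y)\bigr).$$
The projection formula gives, for $x\in E_F^*$ and $f\in F^*$,
\begin{equation}\label{projection}
\theta_E\{x,f\}=\Cor_{E_F/F}\bigl(b_E\cup(x)\bigr)\cup(f)\ \in\ \Cyc_n(F).
\end{equation}

When $m$ is prime to $p$, the next proposition is the restriction--corestriction argument used in \cite{Mer}. In general we use a coflasque resolution, in the manner of \cite{CTS}.

\begin{prop}\label{cores}
For every field $F\supseteq k$, the map
$$\sum_E\theta_E:\ \bigoplus_{E\in\mathcal E}K_2(E_F)\to H^2(F,\mu_n)$$
is surjective.
\end{prop}

\begin{proof}
Let $P=\bigoplus_E\mathbb Z[\Delta/H_E]$, and let $\pi:P\to B$ be the $\Delta$-map which sends the trivial coset of $H_E$ to $b_E$.

We first check that $P^H\to B^H$ is onto for every $H\leq\Delta$. Let $d$ be the order of $B^H$. We may assume $d>1$. The field $E=k(\mu_d)$ belongs to $\mathcal E$ and lies in $L^H$, so $H\leq H_E$ and $n_E=d$. Thus the trivial coset of $H_E$ is fixed by $H$, and its image generates $B^H$.

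In particular $\pi$ is onto. Since $H^1(H,P)=0$, the lattice $C=\ker\pi$ satisfies $H^1(H,C)=0$ for all $H$. By Theorem \ref{EMthm}, it is a direct summand of a permutation lattice.

The absolute Galois group of $F$ acts on these modules through $\Delta$. For a finite $p$-primary module $M$ write $M(2)=M\otimes\mathbb Z_p(2)$. Consider the exact sequence
$$0\to C/nC\xrightarrow{\ \iota\ }C/n^2C\to C/nC\to0,$$
where $\iota$ is multiplication by $n$. The map
$$H^2\bigl(F,(C/n^2C)(2)\bigr)\to H^2\bigl(F,(C/nC)(2)\bigr)$$
is surjective. Indeed, for a permutation lattice in place of $C$ this follows from Shapiro's lemma and Theorem \ref{MSthm}, because symbols lift from $\mu_n^{\otimes2}$ to $\mu_{n^2}^{\otimes2}$. The property passes to direct summands. It follows that $\iota_*$ is injective on $H^3(F,(C/nC)(2))$.

Next consider the exact sequence
$$0\to C/nC\to P/nC\to B\to0$$
and its connecting map $\partial:H^2(F,B(2))\to H^3(F,(C/nC)(2))$. Since $nP\subseteq C$, multiplication by $n$ extends $\iota$ to a map $P/nC\to C/n^2C$. Therefore $\iota_*\partial=0$, and so $\partial=0$.

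Thus every element of $H^2(F,B(2))=H^2(F,\mu_n)$ lifts to $H^2(F,(P/nC)(2))$. The map $P/nC\to B$ factors through $P/nP$, so the element also lifts to
$$H^2\bigl(F,(P/nP)(2)\bigr)=\bigoplus_EH^2\bigl(E_F,\mu_n^{\otimes2}\bigr).$$
On the summand indexed by $E$, the map induced by $\pi$ is $\xi\mapsto\Cor_{E_F/F}(b_E\cup\xi)$. A second application of Theorem \ref{MSthm} finishes the proof.
\end{proof}

\section{The generic Azumaya algebra}

We keep the notation of Section $3$. The homomorphism $b_E$ factors as
$$\mu_n\to\mu_{n_E}\cong\mathbb Z/n_E\hookrightarrow\mathbb Z/n,$$
so $b_E\cup(x)$ is the Kummer character attached to an $n_E$th root of $x$. Hence there is a primitive $n_E$th root of unity $\zeta_E\in E$ such that, over every extension of $E$, the class $b_E\cup(x)\cup(y)$ is represented by the symbol algebra
$$(x,y)_{\zeta_E}=\langle X,Y:\ X^{n_E}=x,\ Y^{n_E}=y,\ XY=\zeta_EYX\rangle .$$

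Let
$$T=\prod_{E\in\mathcal E}\bigl(R_{E/k}\mathbb G_m\bigr)^{2\ell(m_E)},\qquad R=k[T].$$
For each $E$, the ring $E\otimes_kR$ contains universal units $x_{E,i},y_{E,i}$, where $1\leq i\leq\ell(m_E)$. A point of $T(F)$ is an arbitrary assignment of values in $E_F^*$ to these units. We define
$$\mathcal U=\bigotimes_{E\in\mathcal E}\ \Cor_{(E\otimes_kR)/R}\Bigl(\ \bigotimes_{i=1}^{\ell(m_E)}(x_{E,i},y_{E,i})_{\zeta_E}\Bigr).$$
Here the corestriction of an algebra is obtained by Galois descent from the tensor product of its $m_E$ conjugates. This construction preserves the Azumaya property and commutes with base change. It induces the cohomological corestriction on Brauer classes (see \cite[Chapter 8]{Sal}).

\begin{proof}[Proof of Theorem \ref{generic}]
The degree of $\mathcal U$ is $\prod_En_E^{m_E\ell(m_E)}$. The fields in $\mathcal E$ form a strictly increasing chain ending in $L$, and therefore
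\begin{equation}\label{count}
\sum_Em_E\,\ell(m_E)\ \leq\ \frac{m^2}{2}\Bigl(1+\frac14+\frac1{16}+\cdots\Bigr)\ \leq\ m^2 .
\end{equation}
So $\deg\mathcal U$ divides $n^{m^2}$.

Let $A$ be a central simple algebra of exponent dividing $n$ over $F\supseteq k$. By Proposition \ref{cores}, $[A]=\sum_E\theta_E(\xi_E)$ with $\xi_E\in K_2(E_F)$. Each field factor of $E_F$ has degree at most $m_E$ over $F$. Apply Theorem \ref{K2} in every factor, adding trivial symbols where necessary. We obtain
$$\xi_E=\eta_E+\sum_{i=1}^{\ell(m_E)}\{\bar x_{E,i},\bar y_{E,i}\},\qquad \bar x_{E,i},\bar y_{E,i}\in E_F^*,$$
where $\eta_E$ is a sum of symbols $\{x,f\}$ with $x\in E_F^*$ and $f\in F^*$. (For a symbol which arises in one factor, take $x=1$ in the other factors.)

Let $t\in T(F)$ be the point given by the $\bar x_{E,i}$ and $\bar y_{E,i}$. Then
$$[A]-[\mathcal U_t]=\sum_E\theta_E(\eta_E),$$
and this lies in $\Cyc_n(F)$ by \eqref{projection}.
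\end{proof}

\begin{rem}
Over $L\otimes_kR$ the algebra $\mathcal U$ becomes a tensor product of symbol algebras with independent generic entries. It is thus a twisted group algebra of a finite abelian group. The Galois group permutes the homogeneous components, and no grading of $\mathcal U$ itself is asserted. In this respect $\mathcal U$ differs from the generic algebras of \cite{AK}, whose grading is defined over the base ring.
\end{rem}

\section{Crossed products and Brauer dimension}

When the cyclotomic degree is prime to $p$, the bounded factor splits into pieces of small index.

\begin{prop}\label{tame}
Let $p$ be an odd prime different from $\operatorname{char}F$ and let $n>1$ be a power of $p$. Suppose that $m=[F(\mu_n):F]$ is prime to $p$. Then every element of $H^2(F,\mu_n)$ is congruent modulo $\Cyc_n(F)$ to a sum of at most $(p-3)^2/2$ classes of index dividing $n$.
\end{prop}

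\begin{proof}
Take $k=F$ above. Here $m$ divides $p-1$ and $\mathcal E=\{L\}$. By the proof of Theorem \ref{generic}, every class is congruent modulo $\Cyc_n(F)$ to a sum of $\ell(m)$ classes $\theta_L\{x,y\}$. We may therefore assume $m\geq4$.

Let $\omega:\Delta\to(\mathbb Z/n)^*$ be the cyclotomic character. It remains injective modulo $p$, so every $(\mathbb Z/n)[\Delta]$-module is the direct sum of its $\omega^i$-eigenspaces, $i\in\mathbb Z/m$. As in \cite{Mer}, decompose $x=\prod_ix_i$ and $y=\prod_jy_j$ accordingly in $L^*/L^{*n}$. The group $\Delta$ acts on
$$\gamma_{ij}=b_L\cup(x_i)\cup(y_j)\in H^2(L,\mu_n)$$
through $\omega^{i+j-1}$. Since $\Cor_{L/F}$ is $\Delta$-invariant, it kills $\gamma_{ij}$ unless $i+j=1$.

The classes $x_0$ and $y_0$ come from $F^*$, because their $m$th powers are norms and $m$ is prime to $n$. By \eqref{projection} and skew symmetry, the terms with $i=0$ or $j=0$ contribute elements of $\Cyc_n(F)$. This leaves $m-2$ terms $\Cor_{L/F}(\gamma_{ij})$ with $i+j=1$.

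Each of these restricts over $L$ to $m\gamma_{ij}$, which is a symbol class of degree $n$. Its index over $F$ is a power of $p$ dividing $mn$, and hence divides $n$. The total number of such terms is at most
$$(m-2)\,\ell(m)\leq(m-2)^2/2\leq(p-3)^2/2 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the case where $n$ is a power of a prime $p$.

If $p=\operatorname{char}F$, then $A$ is equivalent to a product of cyclic algebras of degrees dividing $n$, by Teichm\"uller's theorem \cite[Section 9.1]{GS}. Such a product is split by an abelian extension, and all assertions follow.

Let $p\neq\operatorname{char}F$, and suppose $(F,n)$ is admissible. Then $L=F(\mu_n)$ is cyclic over $F$, of degree $m\leq\varphi(n)$. Part $(1)$ is Theorem \ref{generic} with $k=F$ and $A_0=\mathcal U_t$. Part $(3)$ is Proposition \ref{tame}.

For part $(2)$, let $N$ be obtained from $L$ by adjoining the $n$th roots of all $F$-conjugates of the elements $\bar x_{E,i}$. Then $N/F$ is Galois, and $[N:F]\leq m\,n^{m^2}$ by \eqref{count}. Over $L$, the algebra $A_0$ is a product of symbols whose first entries are these conjugates, so $N$ splits $A_0$.

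Let $M/F$ be a finite abelian extension which splits $C_1,\ldots,C_r$. Then $MN$ splits $A$, and so $A$ is equivalent to a crossed product with group $G=\Gal(MN/F)$. Since $G$ embeds in $\Gal(M/F)\times\Gal(N/F)$, the subgroup $\Gal(MN/N)$ is central. Thus $[G:Z(G)]\leq[N:F]$.

Suppose next that $(F,n)$ is not admissible. Then $p=2$, the field $F'=F(\sqrt{-1})$ is a quadratic subextension of $L/F$, and $L/F'$ is cyclic. Apply Proposition \ref{cores} to $A\otimes_FF'$, with base field $F'$, and corestrict to $F$. This expresses $2[A]$ as a sum of classes
$$\Cor_{E/F}\bigl(b_E\cup(x)\cup(y)\bigr),$$
where $E$ runs over a chain of fields between $F'$ and $L$. Now apply Theorem \ref{K2} to the extensions $E/F$. Both \eqref{projection} and \eqref{count} remain valid with $m_E=[E:F]$. The arguments above therefore give $(1)$ and $(2)$ for $A\otimes_FA$.

Finally, let $n$ be arbitrary and decompose the class into its primary components. For $(1)$, take the tensor product of the resulting algebras $A_0$. For $(2)$, take the composita of the fields $M$ and of the fields $N$. The bounds follow because $\varphi$ is multiplicative.
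\end{proof}

\begin{proof}[Proof of Corollary \ref{dimension}]
Let $n=\exp(A)$, which we may assume is greater than $1$. The hypothesis gives $H^1(F,\mathbb Z/n)=0$, so every cyclic $F$-algebra of degree dividing $n$ is split. If $\operatorname{char}F=p$, then $A$ is split by Teichm\"uller's theorem.

Otherwise, the abelian extension $F(\mu_n)/F$ has no subextension of degree $p$, so its degree is prime to $p$. By Proposition \ref{tame}, $[A]$ is a sum of at most $(p-3)^2/2$ classes of index dividing $n$.
\end{proof}

The same argument applies to fields with few cyclic extensions or few $p$th power classes.

\begin{cor}
Let $p$ be an odd prime different from $\operatorname{char}F$. Suppose that one of the groups $H^1(F,\mathbb Z/p)$ and $F^*/F^{*p}$ has finite dimension $r$ over $\mathbb F_p$. Then every central simple $F$-algebra of exponent $p$ has index dividing $p^{\,r+(p-3)^2/2}$.
\end{cor}

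\begin{proof}
By bilinearity of the cup product, every element of $\Cyc_p(F)$ is a sum of at most $r$ cyclic classes. Now apply Theorem \ref{main}$(3)$.
\end{proof}

\medskip
Final remarks: Admissibility was used only in order to apply Theorem \ref{EMthm}, and we do not decide whether Theorem \ref{main} holds for $A$ itself without it. We make no claim that the numerical bounds are sharp. The number $r$ of cyclic factors, on the other hand, cannot be bounded in terms of $n$, since algebras of a given exponent $n>1$ can have arbitrarily large index.

\end{document}
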